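\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{thmmeso}{Mesoscopic Theorem}
\newtheorem*{thmmain}{Main Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Y}{\mathbb Y}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\uu}{\mathsf u}
\newcommand{\ww}{\mathsf w}
\newcommand{\jj}{\mathsf j}
\newcommand{\BB}{\mathsf B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
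\newcommand{\JV}{\mathcal I_{\mathrm{JV}}}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ind}{\mathbf 1}

\title{Hydrodynamic large deviations of asymmetric exclusion in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the full large deviation principle, under hyperbolic scaling and with speed $N^d$, for the simple exclusion process in dimension $d\ge2$ driven along a lattice axis. On weak solutions of the Burgers equation the rate function is the Jensen--Varadhan functional. Unlike in one dimension, it is convex and is finite on paths that do not solve the equation. It is given by a variational problem on the transverse scale $\sqrt N$. On that scale we prove a second large deviation principle, whose rate function is explicit.
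\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In a symmetric or weakly asymmetric particle system, a deviation from the hydrodynamic limit is produced by a weak field, and its cost is the energy of that field \cite{KOV,KL}. Strongly asymmetric systems in one dimension behave differently. Jensen \cite{Jen} and Varadhan \cite{Var} found that the Totally Asymmetric Simple Exclusion Process (TASEP) deviates along weak solutions of the Burgers equation, and pays the positive part of the entropy production. They proved the upper bound, and the lower bound around special solutions; see also \cite{Vil}. Quastel and Tsai \cite{QT} obtained the full Large Deviation Principle (LDP) from a determinantal formula. Their rate function is the relaxation of the Jensen--Varadhan functional from a class of elementary solutions.

The hydrodynamic limit itself has long been known in every dimension \cite{Rez}. For $d\ge2$, Barr\'e, Bernardin and Chetrite \cite{BBC} derived a functional of Jensen--Varadhan type from fluctuating hydrodynamics. We know of no LDP under hyperbolic scaling for a strongly asymmetric exclusion process in $d\ge2$. Two of the main one-dimensional tools are missing there: there are no exact formulas, and there is no height function whose order the dynamics preserves.

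In this paper we prove the full LDP in every dimension $d\ge2$, for the nearest-neighbor process that is asymmetric in one lattice direction and symmetric in the others. The answer is not the direct analog of the one-dimensional one. The limiting equation does not couple different lines parallel to the drift, and during the time $N$ a particle travels a distance of order $\sqrt N$ across them. Tubes much wider than $\sqrt N$ therefore deviate independently, which makes the rate function convex. Inside a tube of width $\sqrt N$, weak transverse fields cost as much as non-entropic shocks, and the two mechanisms compete. We first prove an LDP for such a tube. Its rate function is the sum of a Kipnis--Olla--Varadhan term and a Jensen--Varadhan term. The macroscopic rate function is obtained from it by averaging and convexification. It equals the Jensen--Varadhan functional at every weak solution, however irregular, but in general it is smaller than the convex envelope of that functional.

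Each bound meets an obstacle. For the upper bound, the Dirichlet form controls oscillations along the drift only up to the scale $\sqrt N$. We reach the scale $N$ by a div-curl computation in which the logarithm of a marginal density plays the role of the entropy. For the lower bound, the paths are irregular, and the usual contractions do not combine. Antishocks are stable in the supremum norm of the height, whereas transverse fields are stable in the $L^1$ norm of the density. We show that along most lines parallel to the drift \emph{every} small box contains a single planar wave. We then apply the transverse field as a feedback, which makes it additive and restores a comparison principle for heights in the limit.

We close with the earlier work on which the proof draws. Entropies of marginals, and time reversal as a way to produce antishocks, are used in \cite{Jen,Var}; see also \cite{Kos}. Our div-curl functional is a microscopic version of the interaction identity used in \cite{GP}. The ordering of discrepancies is as in \cite{Rez}, and the argument that one entropy selects the viscosity solution is from \cite{DOW2}. Our defects are the flux constraints of \cite{CG,AGS}, written variationally like the planted paths of \cite{DDV}. Convergence through monotonicity and consistency follows \cite{BS}. For vanishing-viscosity models see \cite{BBMN,Mari}, and for the fine structure of weak solutions in one dimension see \cite{DOW1,Marc}.

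\subsection*{Outline}
Section~\ref{s.results} states the Mesoscopic Theorem and the Main Theorem. The rest of the paper has three parts.
\begin{description}
\item[Entropy analysis] Section~\ref{s.upper} proves the mesoscopic upper bound, in a local form that is used again later.
\item[Approximation] Section~\ref{s.planar} describes a path of finite cost on small scales. Section~\ref{s.step} steers the process over one short time step, and Section~\ref{s.lower} joins the steps.
\item[Hydrodynamic large deviations] Section~\ref{s.main} deduces the Main Theorem.
\end{description}

\section{Overview and results}\label{s.results}

\subsection{The process, Burgers, and entropy}
Fix $d\ge2$, $p\ge1$ and $T<\infty$. Let $\Lambda=(\Z/N\Z)\times(\Z/M\Z)^{d-1}$. Write $\eta_z=1$ if $z\in\Lambda$ is occupied and $\eta_z=-1$ otherwise. Each ordered pair $(z,z')$ of neighbors carries a Poisson clock. Its rate is $p$ if $z'=z+e_1$, is $p-1$ if $z'=z-e_1$, and is $1$ otherwise. When the clock rings, a particle at $z$ moves to $z'$ if $z'$ is empty. Bernoulli product measures are invariant, and the time reversal of the stationary process is its mirror image. We write $\nu$ for the uniform measure. When two configurations are run with the same clocks, a site where they differ is a \emph{discrepancy}. Discrepancies move and annihilate in pairs of opposite sign, and are never created.

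A bond $b=(z,z+e_i)$ is \emph{longitudinal} if $i=1$ and \emph{transverse} otherwise. Let $\eta^b$ be $\eta$ with the two spins exchanged, let $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$, and let $c_b(\eta)$ be the rate of $\eta\to\eta^b$, set to zero if $\eta^b=\eta$. For $b=(z,z+e_1)$ put
\[
w_z=c_b(\eta)(\eta_{z+e_1}-\eta_z).
\]
This is $-2$ times the instantaneous particle current. Under the product measure with mean $u$, its expectation is $H(u)=\frac12(u^2-1)$. With $x$ denoting the first coordinate, the hydrodynamic equation is
\begin{equation}\label{e.burgers}\tag{Burgers}
\partial_tu=\partial_xH(u).
\end{equation}
The Bernoulli entropy and its flux are the continuous functions on $[-1,1]$
\[
s(u)=\tfrac{1+u}2\log(1+u)+\tfrac{1-u}2\log(1-u),\qquad q(u)=H(u)s'(u)+\tfrac u2 .
\]
They satisfy $s''=(1-u^2)^{-1}$ and $q'=us'$. Hence
\begin{equation}\label{e.Gamma}
\begin{split}
\Gamma(u,v)&:=(u-v)(q(u)-q(v))-(H(u)-H(v))(s(u)-s(v))\\
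&=\tfrac12\int_v^u\!\!\int_v^u(r-r')(s'(r)-s'(r'))\,dr\,dr'\ \ge\ \tfrac1{12}(u-v)^4 .
\end{split}
\end{equation}
Let $\T=\R/\Z$. For a weak solution $v$ of \eqref{e.burgers} on $(0,T)\times\T$, the Jensen--Varadhan functional $\JV(v)$ is the mass of the positive part of $\partial_ts(v)-\partial_xq(v)$. It is infinite if this distribution is not a finite measure. Finally, fix $\bar\rho\in(-1,1)$ and put $s_0(u)=s(u)-s(\bar\rho)-s'(\bar\rho)(u-\bar\rho)$. By \emph{equilibrium} we mean the product measure with mean $\bar\rho$.

\subsection{Mesoscopic large deviations}
Suppose $M/\sqrt N\to\ell\in(0,\infty)$. Put $\Y=(\R/\ell\Z)^{d-1}$ and $V=N^{(d+1)/2}$. Identify $z=(z_1,z_\perp)$ with the cell at $(x,y)=(z_1/N,\ell z_\perp/M)\in\T\times\Y$, and set
\[
(\uu_N,\ww_N)(t,x,y)=(\eta_z,w_z)(Nt).
\]
The operators $\nabla$ and $\Delta$ always act on $y$. We metrize the weak topology on $[-1,1]$-valued profiles by $\dist(u,u')=\sum_k2^{-|k|}|\hat u(k)-\hat u'(k)|$, and give paths the Skorokhod topology. Only neighborhoods of continuous paths will matter, and these may be taken uniform in time.

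\begin{defn}
A pair $(u,J)$ is \emph{admissible} if $u$ is a continuous path of profiles, $J$ takes values in $\R^{d-1}$,
\begin{equation}\label{e.cons}
\partial_tu=\partial_xH(u)-\nabla\cdot J,\qquad \int s''(u)\big(|\nabla u|^2+|J|^2\big)<\infty ,
\end{equation}
with the convention $0\cdot\infty=0$, and the \emph{entropy production}
\[
\cP=\partial_ts(u)-\partial_xq(u)+\nabla\cdot(s'(u)J)-s''(u)\nabla u\cdot J
\]
is a finite signed measure on $(0,T)\times\T\times\Y$. With $\inf\emptyset=\infty$, define
\[
\cI_\ell(u)=\inf\Big\{\frac14\int s''(u)|J+\nabla u|^2+\|\cP_+\|\ :\ (u,J)\text{ admissible}\Big\}.
\]
\end{defn}
\noindent Note that $\cP=0$ for smooth pairs, and that $s'(u)J\in L^2$ because $(1-u^2)s'(u)^2$ is bounded.

\begin{thmmeso}
Let $M/\sqrt N\to\ell$. For deterministic initial conditions with $\uu_N(0)\to u_0$, the process $\uu_N$ satisfies the LDP with speed $V$. The rate function is $\cI_\ell(u)$ if $u(0)=u_0$ and $+\infty$ otherwise. In equilibrium the LDP holds with rate function $\int s_0(u(0))+\cI_\ell(u)$.
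\end{thmmeso}

\subsection{The main result}
Now take $M=N$, identify $z$ with the cell at $(x,Y)=z/N\in\T\times\T^{d-1}$, and define $(\uu_N,\ww_N)$ as before. This pair lives in a bounded subset of $L^2([0,T]\times\T^d;\R^2)$, which we give the weak topology. For $(v,w)\in L^2([0,T]\times\T;\R^2)$ set
\[
\cK_\ell(v,w)=\ell^{1-d}\inf\Big\{\int s_0(u(0))+\cI_\ell(u)\ :\ \ell^{1-d}\int_\Y(u,H(u))\,dy=(v,w)\Big\}.
\]
Let $\cK$ be the largest convex lower-semicontinuous function below all the $\cK_\ell$, and define
\[
\cJ(u,w)=\int_{\T^{d-1}}\cK\big(u(\cdot,\cdot,Y),w(\cdot,\cdot,Y)\big)\,dY .
\]
For comparison, let $\cK_{\mathrm{JV}}(v,w)$ equal $\int s_0(v(0))+\JV(v)$ if $v$ is a weak solution and $w=H(v)$, and $+\infty$ otherwise.

\begin{thmmain}
Let $d\ge2$ and $M=N$, and start the process in equilibrium. Then $(\uu_N,\ww_N)$ satisfies the LDP with speed $N^d$ and rate function $\cJ$. Moreover:
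\begin{enumerate}
\item[(a)] For every weak solution $u$ of \eqref{e.burgers} on $[0,T]\times\T^d$ with values in $[-1,1]$,
\[
\cJ(u,H(u))=\int_{\T^d}s_0(u(0))+\int_{\T^{d-1}}\JV(u(\cdot,\cdot,Y))\,dY .
\]
\item[(b)] $\cJ$ is convex, and $\cJ(u,w)<\infty$ for some pairs in which $u$ is not a weak solution.
\item[(c)] For large $T$, the function $\cK$ is not the closed convex envelope of $\cK_{\mathrm{JV}}$.
\end{enumerate}
\end{thmmain}
\noindent Off weak solutions we do not solve the variational problem for $\cK$ in closed form. We also do not treat general jump kernels.

\subsection{Planar waves}
A \emph{planar wave} is a function $k(t,x)$ on $\R^2$ that is the maximum or the minimum of two functions $u_\pm x+H(u_\pm)t+\text{const}_\pm$, with $u_\pm\in[-1,1]$. A minimum with slopes $u_->u_+$ is an \emph{antishock}. Its kink moves along a line. Its velocity, amplitude, and entropy production per unit time are
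\[
c=-\frac{u_-+u_+}2,\qquad a=\frac{u_--u_+}2,\qquad \jj=\frac12\int_{u_+}^{u_-}(u_--r)(r-u_+)s''(r)\,dr .
\]
The other planar waves are \emph{entropic}. They satisfy $k(t)=\HL_tk(0)$, where
\[
\HL_tk(x)=\sup_{x'}\Big\{k(x')-\frac t2-\frac{(x-x')^2}{2t}\Big\}.
\]
Until Section~\ref{s.main} we work on the mesoscopic scale, and drop factors $1+o(1)$ that come from $M/\sqrt N\to\ell$.

\section{Entropy analysis: the upper bound}\label{s.upper}

\subsection{Flows and their cost}
In this section $t\in[0,NT]$ is microscopic time, except in the arguments of macroscopic functions. Let $\Q_N$ be a law on paths with finite entropy relative to the law $\P$ of the process with some initial distribution. Let $\mu=\mu_t$ be its marginal at time $t$, and let $j_b(t,\eta)\,dt$ be the expected number of jumps $\eta\to\eta^b$. We view $j_b$ and
\[
\alpha_b(\eta)=c_b(\eta)\mu(\eta),\qquad\alpha_b^*(\eta)=c_b(\eta)\mu(\eta^b)
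\]
as measures on configurations. Thus $\dot\mu(f)=\sum_bj_b(\nabla_bf)$. With $\psi(j|\alpha)=j\log(j/\alpha)-j+\alpha$, put
\[
\Psi_b=\sum_\eta\psi(j_b|\alpha_b),\qquad\Psi_b^*=\sum_\eta\psi(j_b|\alpha_b^*),\qquad D_b=\Psi_b+\Psi_b^* .
\]
For bounded $f_b(t,\eta)$, the variable $\exp\{\sum_{\text{jumps}}f_b-\int\sum_bc_b(e^{f_b}-1)dt\}$ has $\P$-mean one. Apply the entropy inequality and optimize over $f_b$ to get
\begin{equation}\label{e.budget}
\int_0^{NT}\sum_b\Psi_b\,dt\le\Ent(\Q_N|\P).
\end{equation}
Let $\cC_N$ be the measure on $[0,T]\times\T\times\Y$ that puts mass $V^{-1}\Psi_b\,dt$ at the rescaled position of $(t,b)$. Let $J_N$ be the field whose component at a transverse bond is $\sqrt N\,j_b(\eta_z-\eta_{z+e_i})$.

Put $K=\lfloor\log\log N\rfloor$. Let $\BB_z$ be the cube of radius $K$ around $z$, and let $\rho_z$ be the average of $\eta$ over it. The symbol $\E$ denotes the average over $t$, over translations, and over $\eta\sim\mu_t$.

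\begin{prop}\label{p.upper}
Suppose that $\cC_N$ has bounded mass and that $\uu_N$ converges in probability to a deterministic continuous path $u$. Then $\E|\rho_z-u|\to0$, and $\ww_N\to H(u)$ weakly in probability. Along a subsequence, $\cC_N\to\cC$ and $J_N\to J$ as distributions, $(u,J)$ is admissible, and
\begin{equation}\label{e.local}
\tfrac14s''(u)|J+\nabla u|^2+\cP_+\le\cC .
\end{equation}
\end{prop}

The proof occupies the rest of this section. We may replace $\Q_N$ by $(1-\frac1N)\Q_N+\frac1N\P_\nu$. By convexity this does not increase $\Psi_b$, and it does not affect the limits of $\uu_N$ and $J_N$. So we assume that $\mu_t$ is bounded below for each $N$.

\subsection{Information}
For $I\subset\Lambda$ let $\mu^I$ be the marginal on $I$, and put $S^I(\eta)=\log(2^{|I|}\mu^I(\eta|_I))$. If $A$ depends only on the spins in $I$, then
\begin{equation}\label{e.ddt}
\frac d{dt}\mu\big(A(S^I-1)\big)=\sum_bj_b\big(\nabla_b(AS^I)\big).
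\end{equation}
Write $m_z^I=\mu(\eta_z\mid\eta|_{I\setminus\{z\}})$. We record three identities.

\emph{Adding a site.} For $z\notin I$,
\begin{equation}\label{e.add}
S^{I\cup\{z\}}-S^I=\log(1+\eta_zm_z^I).
\end{equation}
This variable $X$ has mean $\mu(s(m_z^I))$ and satisfies $\mu(e^{|X|})\le3$. By Jensen's inequality the last bound also holds for $X=(S^{I'}-S^I)/|I'\setminus I|$ whenever $I\subsetneq I'$.

\emph{Boundary bonds.} If $z$ is the only endpoint of $b$ in $I$, then
\begin{equation}\label{e.bdry}
\nabla_bS^I=s'(m_z^I)\,\nabla_b\eta_z .
\end{equation}
Summing out the spins off $I$ shows that $\alpha_b(e^{\nabla_bS^I})\le C$ and $\alpha^*_b(e^{-\nabla_bS^I})\le C$.

\emph{Interior bonds.} If $b\subset I$, the marginals on $I$ satisfy $\alpha_b^{*I}=\alpha_b^Ie^{\nabla_bS^I}$. Hence
\begin{equation}\label{e.int}
j_b^I\,\nabla_bS^I=\psi(j_b^I|\alpha_b^I)-\psi(j_b^I|\alpha_b^{*I})+\alpha_b^{*I}-\alpha_b^I .
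\end{equation}
By the log-sum inequality, the two $\psi$ terms have total mass at most $\Psi_b$ and $\Psi_b^*$. For the last two terms we use that $c_b(\eta^b)-c_b(\eta)$ equals $\frac12(\eta_{z+e_1}-\eta_z)$ for longitudinal $b$ and zero for transverse $b$.

Taking $I=\Lambda$ and $A=1$ gives $\int\sum_b\Psi_b^*\le\int\sum_b\Psi_b+|\Lambda|\log2$. Therefore
\begin{equation}\label{e.D}
\E D_b=O(1/N).
\end{equation}

\subsection{Local equilibrium}
Put $\kappa_b=\min(\alpha_b,\alpha_b^*)$ and $n_b=j_b-\kappa_b$. For transverse $b$, symmetry gives $\kappa_b(\nabla_bf)=0$ for every $f$. Young's inequality reads $|j-\alpha|r\le\psi(j|\alpha)+\alpha r^2e^r$ for $r\ge0$. For every $X$ and $\theta>0$ it gives
\begin{equation}\label{e.young}
\sqrt N\,|n_b|(|X|)\le\theta^{-1}ND_b+\theta\,\kappa_b\big(X^2e^{\theta|X|/\sqrt N}\big).
\end{equation}
Call $X$ \emph{tame} if $\kappa_b(e^{|X|/2})\le C$. The variables in \eqref{e.add} and \eqref{e.bdry} are tame. For tame $X$, the average of $|n_b|(|X|)$ is $O(N^{-1/2})$. Young's inequality applied to $j_b-\alpha_b$ and $j_b-\alpha_b^*$ likewise gives
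\begin{equation}\label{e.tv}
\E\sum_\eta|\mu(\eta)-\mu(\eta^b)|=O(N^{-1/2}).
\end{equation}
So for tame $X$ we may compute $j_b(X)$, on average and up to $o(1)$, as $\mu(c_bX)$ with $X$ truncated at a level that tends to infinity after $N$. We use this truncation without further mention. It also deals with the singularities of $s'$ and of the logarithm.

\begin{lem}\label{l.le}
Let $g_z$ be a fixed function of the spins at $z$ and at a given neighbor, with Bernoulli mean $\bar g$. There are numbers $\e_z(t)$ with $\E\e_z\to0$ such that the following hold.
\begin{enumerate}
\item[(a)] If $I$ and its complement each contain at least $K/2$ sites of $\BB_z$, then $\mu|m_z^I-\rho_z|\le\e_z$.
\item[(b)] If $|Z|\le1$ depends only on $\rho_z$ and the spins off $\BB_z$, then $|\mu(Z(g_z-\bar g(\rho_z)))|\le\e_z$. The average of $g$ over $\BB_z$ is within $\e_z$ of $\bar g(\rho_z)$ in $L^1(\mu)$.
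\item[(c)] $\E|\rho_z-\rho_{z+v}|^2\le C(|v|N^{-1/2}+K^{-d})$ for every $v\in\Z^d$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\tilde\mu$ be $\mu$ symmetrized over the permutations of $\BB_z$. Each permutation is a product of at most $K^C$ neighbor exchanges, so $\E\|\mu-\tilde\mu\|\to0$ by \eqref{e.tv}. Under $\tilde\mu$, part (b) is a statement about sampling without replacement.

For (a), assume $z\notin I$. Let $r$ and $r'$ be the averages of $\eta$ over $\BB_z\cap I$ and $\BB_z\setminus I$. Both are within $CK^{-1/2}$ of $\rho_z$ in $L^1(\tilde\mu)$. For $Z=\sgn(m_z^I-r)$, which depends only on $\eta|_I$, we have $\mu|m_z^I-r|=\mu(Z(\eta_z-r))$ and $\tilde\mu(Z(\eta_z-r))=\tilde\mu(Z(r'-r))$. This proves (a).

For (c), write $(\rho_z-\rho_{z+v})^2$ as the average over $z'\in\BB_z$ of $(\eta_{z'}-\eta_{z'+v})(\rho_z-\rho_{z+v})$. Exchanging $z'$ and $z'+v$ changes the sign of this term, up to $O(K^{-d})$. This exchange is a product of $O(|v|)$ neighbor exchanges, so \eqref{e.tv} applies.
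\end{proof}

\subsection{Two blocks along the drift}

\begin{lem}\label{l.two}
If $\sqrt N\le L=o(N)$, then $\E|\rho_z-\rho_{z+Le_1}|\to0$.
\end{lem}
\begin{proof}
Let $B$ be a transverse cube of side $R=\lfloor\sqrt L\rfloor$. For a lattice coordinate $x$, let $\bar\eta_x$ and $\bar w_x$ be the averages of $\eta$ and $w$ over the slice $\{x\}\times B$. Since $R=o(\sqrt N)$, Lemma~\ref{l.le}(c) shows that $\rho$ is asymptotically constant on a slice and its neighbors. Expanding a square and using Lemma~\ref{l.le}(b) then shows that $\bar\eta_x-\rho_z$ and $\bar w_x-H(\rho_z)$ tend to zero in mean, for $z$ in the slice.

Put $I_x=[x,x+L]\times B$, $S_x=S^{I_x}$ and $A_x=\bar\eta_{x+L}-\bar\eta_x$. For a function $f$ write $\delta f=f(\rho_{z+Le_1})-f(\rho_z)$, with $z$ in the first slice. Apply \eqref{e.ddt} to $(I_x,A_x)$, divide by $|B|$, and average over time and translations. The left side is $O(L/N)$. On the right side use
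\[
\nabla_b(AS)=A(\eta^b)\nabla_bS+S\nabla_bA .
\]
There are four contributions.

(1) \emph{Transverse bonds leaving $I_x$.} Here $j_b$ may be replaced by $n_b$. There are $O(L|B|/R)$ such bonds, and $\nabla_bS$ is tame. Only $O(|B|/R)$ of them change $A$. For those, $|S\nabla_bA|\le CL|S|/|I_x|$, and $S/|I_x|$ is tame. The contribution is $O(L/(R\sqrt N))=o(1)$.

(2) \emph{The term $A(\eta^b)\nabla_bS$ for $b\subset I_x$.} Use \eqref{e.int}. By \eqref{e.D} the $\psi$ terms give $O(L/N)$. The other terms give $\mu(A\,(c_b(\eta^b)-c_b))-\mu(c_b\nabla_bA)$. The first part telescopes to $\frac12|B|\mu(A^2)$, and the second sums to $O(1)$. The contribution is $\frac12\E(\delta\rho)^2+o(1)$.

(3) \emph{The same term for longitudinal bonds leaving $I_x$.} By \eqref{e.bdry} and Lemma~\ref{l.le}(a), $c_b\nabla_bS$ may be replaced by $ws'(\rho)$ at the right end and by $-ws'(\rho)$ at the left end. Replace $A(\eta^b)$ by $\delta\rho$ and use Lemma~\ref{l.le}(b). The contribution is $\E[\delta\rho\,\delta(Hs')]+o(1)$.

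(4) \emph{The term $S\nabla_bA$ for longitudinal bonds.} (It vanishes for transverse $b\subset I_x$.) For $b=(z,z+e_1)$ with $z_\perp\in B$, summation by parts gives
\[
\sum_xS_x\nabla_bA_x=-(\eta_{z+e_1}-\eta_z)\sum_x(\ind_{z_1=x+L}-\ind_{z_1=x})\frac{S_{x+1}-S_x}{|B|}.
\]
The last fraction is tame. It arises from adding one slice and removing another. Do this site by site and use \eqref{e.add}. By Lemma~\ref{l.le}(a), each conditional mean may be replaced by the average $\bar\eta$ over its slice. The slice average of $\log(1+\eta_z\bar\eta)$ is $s(\bar\eta)$. So the fraction is asymptotic to $\delta s$, and the contribution is $-\E[\delta H\,\delta s]+o(1)$.

Since $q=Hs'+u/2$, the sum is $\E\,\Gamma(\rho_{z+Le_1},\rho_z)+o(1)$. Now use \eqref{e.Gamma}.
\end{proof}

\subsection{Proof of Proposition~\ref{p.upper}}
\textbf{Step 1: the equation.}
Average $\rho_{z+v}$ over $v\in[\e N,2\e N]\times[0,\e\sqrt N]^{d-1}$. As $N\to\infty$ the result converges to the corresponding average of $u$. By Lemmas~\ref{l.le}(c) and \ref{l.two}, its distance from $\rho_z$ vanishes as $N\to\infty$ and then $\e\to0$. Hence $\E|\rho_z-u|\to0$, and Lemma~\ref{l.le}(b) gives $\ww_N\to H(u)$.

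For a smooth field $E$ and a transverse bond, put $f=E_i(\eta_z-\eta_{z+e_i})/(2\sqrt N)$. Then $\Psi_b\ge j_b(f)-\alpha_b(e^f-1)$, and likewise with stars. These bounds also hold for the costs computed from the marginals on any $I\supset b$. By \eqref{e.young}, $J_N$ is bounded in $L^1$, so we may pass to a limit $J$. Multiply the two lower bounds by $N$ and sum over $i$. As distributions, they converge to
\[
\tfrac12E\cdot(J\pm\nabla u)-\tfrac14(1-u^2)|E|^2,
\]
with $+$ for $\Psi$ and $-$ for $\Psi^*$. Optimize over $E$. This shows that the limiting transverse costs dominate $\frac14s''(u)|J\pm\nabla u|^2$. In particular the integral in \eqref{e.cons} is finite, and $\cC\ge\frac14s''(u)|J+\nabla u|^2$. The equation in \eqref{e.cons} is the limit of $\dot\mu(\eta_z)=\sum_bj_b(\nabla_b\eta_z)$.

\medskip\noindent\textbf{Step 2: the entropy inequality.}
Let $\phi\ge0$ be smooth and compactly supported in time. After adding a small generic multiple of $\chi(t)(2+\sin2\pi x)$, with $\chi$ a cutoff, we may assume that $\partial_x\phi\ne0$ a.e.\ on $\{\partial_t\phi\ne0\}$. Put $I(t,r)=\{z:\phi(t/N,z)>r\}$ and
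\[
\Phi(t)=\int_0^\infty\mu_t(S^{I(t,r)})\,dr .
\]
This function vanishes at both ends of the time interval. We compute the limit of $V^{-1}\int\dot\Phi\,dt$. Near a point where a spatial derivative of $\phi$ is nonzero, $\phi$ is strictly monotone along a lattice line. So Lemma~\ref{l.le}(a) applies at the boundary of the level sets there. Points where the relevant derivative is small contribute little, by tameness.

The motion of the sets contributes $N^{-1}\sum_z\partial_t\phi\,\mu(S^{I_z\cup\{z\}}-S^{I_z})$, where $I_z$ consists of the sites that precede $z$ in decreasing order of $\phi$. By \eqref{e.add} this yields $\int s(u)\partial_t\phi$.

A bond is interior for a set of $r$ whose length is the minimum of $\phi$ on the bond. In \eqref{e.int}, the first term yields at most $\int\phi\,d\cC$. By Step 1 the second yields at most $-\frac14\int\phi\,s''(u)|J-\nabla u|^2$. The last two terms yield $-\frac12\int u\,\partial_x\phi$ after summation by parts.

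A bond is a boundary bond for a set of $r$ whose length is the absolute increment of $\phi$ across it. By \eqref{e.bdry}, the longitudinal ones yield $-\int H(u)s'(u)\partial_x\phi$. For the transverse ones, replace $j_b$ by $n_b$, and then replace $s'(m_z^I)$ in \eqref{e.bdry} by a smooth function $\lambda(t,x,y)$. This yields $\int\lambda J\cdot\nabla\phi$. By \eqref{e.young}, the limiting error is at most
\[
C\theta^{-1}+C\theta\int(1-u^2)(s'(u)-\lambda)^2 .
\]
Let $\lambda\to s'(u)$ in this weighted norm, and then let $\theta\to\infty$. Altogether,
\[
0\le\int\big(s(u)\partial_t\phi-q(u)\partial_x\phi+s'(u)J\cdot\nabla\phi\big)+\int\phi\,d\cC-\frac14\int\phi\,s''(u)|J-\nabla u|^2 .
\]
Equivalently, $\cP\le\cC-\frac14s''(u)|J+\nabla u|^2$. The right side is a nonnegative finite measure, which gives \eqref{e.local}. Testing $\cP$ with functions of $t$ alone shows that $\cP_-$ is finite too. \qed

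\section{Approximation: paths of finite cost on small scales}\label{s.planar}

For $\zeta=(t,x,y)$ and $\tau>0$, define the rescaling
\[
u_{\zeta,\tau}(t',x',y')=u(t+\tau t',x+\tau x',y+\sqrt\tau y'),
\]
extending $u$ periodically in space and by zero in time. Vector fields are rescaled with an additional factor $\sqrt\tau$. This preserves \eqref{e.cons}. The measures $\cP$, $s''(u)|\nabla u|^2$ and $s''(u)|J|^2$ transform in the same way: they are pushed forward and divided by $\tau^{(d+1)/2}$.

\begin{prop}\label{p.planar}
Let $(u,J)$ be admissible and let $G$ be a square-integrable vector field. There are sets $\cG_\tau\subset[\sqrt\tau,T-\sqrt\tau]\times\Y$, whose complements in $[0,T]\times\Y$ have measure tending to zero with $\tau$, with the following property. Call a sequence $(\zeta_n,\tau_n)$ \emph{good} if $\tau_n\to0$ and $(t_n,y_n)$ differs from a point of $\cG_{\tau_n}$ by $(O(\tau_n),O(\sqrt{\tau_n}))$. Every good sequence has a subsequence along which, for some planar wave $k$, the rescalings satisfy:
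\begin{enumerate}
\item[(a)] $u_n\to\partial_xk$ in $L^1_{\rm loc}$, and $J_n,G_n\to0$ in $L^2_{\rm loc}$. Also $\cP_n$ converges, as a distribution, to the entropy production of $\partial_xk$.
\item[(b)] The traces $u_n|_{t=0}$ and $H(u_n)|_{x=0}$ converge weakly$^*$ in $L^\infty$ to $\partial_xk(0,\cdot)$ and $\frac d{dt}k(\cdot,0)$.
\end{enumerate}
\end{prop}
\noindent There is no restriction on $x_n$. The traces in (b) exist because of \eqref{e.cons}.

\begin{proof}
\textbf{Step 1: the production has one sign.}
For a finite measure $\omega\ge0$, let $\omega_{R,\tau}(\zeta)$ be the mass of its rescaling in the ball of radius $R$. Enlarging the ball to include all $x$ gives
\[
\int\sup_x\omega_{R,\tau}(t,x,y)\,dt\,dy\le C_R\|\omega\| .
\]
If $\omega$ is absolutely continuous, the left side tends to zero with $\tau$: approximate $\omega$ by a bounded density. The same is true with $\min\{(\cP_+)_{R,\tau},(\cP_-)_{R,\tau}\}$ in place of $\omega_{R,\tau}$: approximate $\cP_\pm$ by measures with disjoint compact supports. Letting $R\to\infty$ slowly, we find $\cG_\tau$ such that along good sequences
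\[
s''(u_n)(|\nabla u_n|^2+|J_n|^2)+|G_n|^2\to0\quad\text{in }L^1_{\rm loc},
\]
and, along a subsequence, one of $(\cP_n)_\pm$ tends to zero locally. The other is locally bounded, because $\cP_n$ is bounded as a distribution.

\medskip\noindent\textbf{Step 2: the limits are convex or concave.}
Let $v_n(t,x)$ be the average of $u_n$ against a fixed bump function of $y$. By Poincar\'e's inequality, $u_n-v_n\to0$ in $L^2_{\rm loc}$. Hence $\partial_tv_n-\partial_xH(v_n)$ and $\partial_ts(v_n)-\partial_xq(v_n)$ are sums of locally bounded measures and of terms that vanish in $H^{-1}_{\rm loc}$. They are also bounded in $W^{-1,\infty}$, so they are precompact in $H^{-1}_{\rm loc}$ by Murat's lemma. By the div-curl lemma, the Young measure $\pi$ of $v_n$ satisfies $\iint\Gamma\,d\pi\,d\pi=0$ at almost every point; see \cite{Daf} for both lemmas. By \eqref{e.Gamma}, a subsequence of $u_n$ converges in $L^1_{\rm loc}$. The limit is $U=\partial_xk$, where $\partial_tk=H(\partial_xk)$ a.e.\ on $\R^2$, and its entropy production has one sign. This gives the convergences in (a). For (b), note that by \eqref{e.cons} the integrals of $u_n$ against a test function of $(x,y)$ are equicontinuous in $t$, and those of $H(u_n)$ against a test function of $(t,y)$ are equicontinuous in $x$.

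Suppose the production is nonpositive. The other case follows on replacing $k(t,x)$ by $-k(-t,-x)$. We recall from \cite{DOW2} why $k$ is a viscosity solution. It is a supersolution because $H$ is convex. Let $k-\varphi$ have a strict local maximum, equal to zero, with $\varphi$ smooth. Test the entropy inequality with $(k-\varphi+\delta)_+$ near that point. Let $\pi$ be a limit, as $\delta\to0$, of the distribution of $U$ on the set where this test function is positive. The derivatives of $k$ and $\varphi$ have the same averages on that set. So at the maximum point $\partial_x\varphi=\int r\,d\pi$ and $\partial_t\varphi=\int H\,d\pi$. The entropy inequality becomes $\iint\Gamma\,d\pi\,d\pi\le0$. Hence $\pi$ is a point mass and $\partial_t\varphi=H(\partial_x\varphi)$.

Thus $k(t)=\HL_{t+t_0}k(-t_0)$ for all large $t_0$. This formula bounds the space-time Hessian of $k$ below by $-C/(t+t_0)$. So $k$ is convex on $\R^2$.

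\medskip\noindent\textbf{Step 3: mergers of shocks are rare.}
Measure distances by $\int e^{-|\zeta|}|U-U'|\,d\zeta$, and let $\mathsf d(U)$ be the distance from $U$ to the derivatives of planar waves. A translation by $\zeta$ changes $\mathsf d$ by a factor of at most $e^{|\zeta|}$. Fix $\delta>0$; the constants below depend on $\delta$.

Let $k$ be a convex solution with $|\partial_xk|\le1$, and let $U=\partial_xk$. The gradient of $k$ lies on an arc of a parabola, so its Monge--Amp\`ere measure has mass at most $1$. If this measure vanishes, the convex hull of the gradients has no interior. Then the gradient takes at most two values, and $k$ is planar. Monge--Amp\`ere measures are weakly continuous under locally uniform convergence. So by compactness, $\mathsf d(U)\ge\delta$ forces a mass of at least $c$ in the ball of radius $C$. We conclude:
\begin{enumerate}
\item[(i)] The set of translations $(t,x)$ after which $\mathsf d(U)\ge\delta$ has area at most $C$.
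\item[(ii)] If $\mathsf d(U)\ge\delta$ and $L\ge C$, the production of $U$ in $(-L,L)\times(-2L,2L)$ has total variation at least $cL$.
\end{enumerate}
For (ii), the nondecreasing function $U(0,\cdot)$ increases by at least $c$ on $[-C,C]$. After a bounded time the characteristics from this interval have merged into one shock of size at least $c$. This shock persists and has speed at most one. Both statements also hold for concave $k$.

Let $\mathcal B_\tau=\{\zeta:(t,y)\in\cG_\tau,\ \mathsf d(u_{\zeta,\tau})>2\delta\}$. Let $\mathbf Q(\zeta)$ be the open box centered at $\zeta$ with half-sides $L\tau$ in $t$, $2L\tau$ in $x$, and $\sqrt\tau$ in $y$. For fixed $L$ and small $\tau$, Step 2 and (i)--(ii) show that every $\zeta\in\mathcal B_\tau$ satisfies
\[
|\mathcal B_\tau\cap3\mathbf Q(\zeta)|\le C\tau^{(d+3)/2},\qquad|\cP|(\mathbf Q(\zeta))\ge cL\tau^{(d+1)/2}.
\]
A maximal disjoint family of these boxes gives $|\mathcal B_\tau|\le C\tau\|\cP\|/L$. As $L$ is arbitrary, $|\mathcal B_\tau|=o(\tau)$. If $(t,y)\in\cG_\tau$ and $\mathsf d(u_{\zeta,\tau})>6\delta$ for one $x$, then $\mathcal B_\tau$ contains an $x$-interval of length $\tau$ above $(t,y)$. So such $(t,y)$ have measure $o(1)$. Remove them from $\cG_\tau$, and let $\delta\to0$ slowly.
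\end{proof}

\section{Approximation: one time step}\label{s.step}

\subsection{Defects and the splitting scheme}
Fix $\tau\le1/8$ and a partition of $\Y$ into equal cubes. A \emph{defect} consists of a cube $Q$, the slopes $u_\pm$ of an antishock, and a segment $\gamma:[0,\tau]\to\T$ with the velocity $c$ of that antishock. Its \emph{cost} is $\tau|Q|\jj$. We consider finite families of defects in which segments with the same cube are disjoint. Lift the segments periodically to $\R$, and for $y\in\Y$ define
\[
\cS^y_{t,t'}k(x)=\sup_{\xi(t')=x}\Big\{k(\xi(t))+\int_t^{t'}\Big(-\frac{1+\dot\xi^2}2+\sum_{i:\,y\in Q_i}\frac{a_i^2}2\ind_{\xi=\gamma_i}\Big)\Big\}.
\]
The basic properties of $\cS^y$ are collected in Lemma~\ref{l.S}.

Given a source $g(t,x,y)$, write $\hat g=\int_0^xg$. For a mesh $\sigma$ that divides $\tau$, put $t_n=n\sigma$ and
\begin{equation}\label{e.scheme}
h^\sigma_{n+1}=\cS^y_{t_n,t_{n+1}}\big[e^{\sigma\Delta}h_n^\sigma\big]+\int_{t_n}^{t_{n+1}}e^{(t_{n+1}-t)\Delta}\hat g(t)\,dt .
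\end{equation}
Each step is a contraction in the norm $\|h\|_*=\int_\Y\sup_{x\in\R}|h(x,y)|\,dy$.

\begin{prop}\label{p.step}
Let $v_0=\partial_xh_0$ be a profile. Suppose that $|v_0|\le r$ and that all defects have $|u_\pm|\le r$. Let $F$ be a smooth vector field that vanishes for $(t,x)$ near the segments. Put $g=-\nabla\cdot F$, and suppose $r':=r+\tau\|g\|_\infty<1$.
\begin{enumerate}
\item[(a)] As $\sigma\to0$, the scheme started from $h_0$ converges in $\|\cdot\|_*$ to a function $h$. Its derivative $v=\partial_xh$ satisfies $|v|\le r'$, and $\partial_th=H(v)+\Delta h+\hat g$.
\item[(b)] If $\beta\ge0$ is smooth and convex, has bounded second derivative, and vanishes at all the $u_\pm$, then
\[
\int\beta(v(\tau))\le\int\beta(v_0)+\frac14\int_0^\tau\!\!\int\beta''(v)|F|^2 .
\]
\item[(c)] For all initial configurations with $\uu_N(0)\to v_0$ and all $\delta>0$,
\[
\liminf_{N\to\infty}\frac1V\log\P\Big[\sup_{t\le\tau}\dist(\uu_N(t),v(t))<\delta\Big]\ge-\frac14\int s''(v)|F|^2-\sum_i\tau|Q_i|\jj_i .
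\]
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{p.step}}
We construct a controlled process and show that its limit points are given by the scheme. The argument should first be run with no defects and $F=0$. Then Steps 1 and 3 are void and there is no control. The outcome is the hydrodynamic limit, in probability. For data independent of $y$ the limit is given by $\HL_t$. We use this case in Step 1.

\medskip\noindent\textbf{Step 1: a reference process for each defect.}
Let $U$ be the following solution of \eqref{e.burgers}, independent of $y$. At time $\tau$ it equals $u_-$ on the half circle to the left of $\gamma(\tau)$ and $u_+$ on the other half. At earlier times the jump at $\gamma(t)$ persists and the other jump opens into a fan. The mirror image of the time reversal of $U$ is an entropy solution, and $\int s(U(\tau))-\int s(U(0))=\ell^{d-1}\tau\jj$.

Take a copy $\xi$ of the process on all of $\Lambda$, started from $\nu$. Let $\mathcal E$ be the event that its profile stays within $\delta_N$ of $U$, and let $\mathcal E^0\supset\mathcal E$ be the same event at time zero only. If $\delta_N\to0$ slowly, time reversal, the hydrodynamic limit, and the static LDP give
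\[
\P_\nu[\mathcal E]\ge e^{-V(\int s(U(\tau))+o(1))},\qquad\P_\nu[\mathcal E\mid\mathcal E^0]\ge e^{-V(\ell^{d-1}\tau\jj+o(1))}.
\]
The \emph{tube} of the defect is $\{|x-\gamma(t)|<\e\}\times Q$. Choose $\e$ so small that the tubes are disjoint, that $F$ vanishes on them, and that $U=u_\pm$ on the two sides of $\gamma$ in the tube. The event $\mathcal E$ is invariant under transverse translations, and entropy relative to a product measure is superadditive. So, given $\mathcal E$, the clocks in the tube have entropy at most $V(\tau|Q|\jj+o(1))$.

\medskip\noindent\textbf{Step 2: the controlled process.}
Define $\tilde\P$ as follows. The references $\xi^i$ are independent, and $\xi^i$ is conditioned on $\mathcal E_i^0$. In the $i$-th tube $\eta$ uses the clocks of $\xi^i$. Elsewhere it uses clocks of its own, with the transverse rates changed to
\[
\tilde c_b=c_b\Big(1+\frac{F_i\,\vartheta(\rho_z)(\eta_z-\eta_{z+e_i})}{2\sqrt N}\Big),\qquad b=(z,z+e_i).
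\]
Here $\vartheta$ is smooth on $[-1,1]$ and equals $s''$ on $[-r',r']$. Put $\Q_N=\tilde\P[\,\cdot\mid\bigcap_i\mathcal E_i]$. By the chain rule, the law of $\eta$ under $\Q_N$ has entropy relative to $\P$ at most
\begin{equation}\label{e.entQ}
V\Big(\sum_i\tau|Q_i|\jj_i+o(1)\Big)+\Q_N\Big[\int_0^{N\tau}\sum_b\psi(\tilde c_b|c_b)\,dt\Big]=O(V).
\end{equation}
By the exponential tightness \eqref{e.tight} below, $\uu_N$ is tight under $\Q_N$, with continuous limits. Let $v$ be a path in the support of a limit law. Condition $\Q_N$ on a slowly shrinking neighborhood of $v$, of probability at least $1/N$, and call the result $\Q_N'$. Then
\begin{equation}\label{e.entQ'}
\Ent(\Q_N'|\tilde\P)\le V\Big(\ell^{d-1}\tau\sum_i\jj_i+o(1)\Big).
\end{equation}
Proposition~\ref{p.upper} applies to $\eta$ and to each $\xi^i$ under $\Q_N'$. In particular $(v,J)$ is admissible for a limit $J$ of $J_N$.

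We claim that the references use up the entire budget \eqref{e.entQ'}. Fix $\e'>0$. Consider the jumps of each $\xi^i$ with $|x-\gamma_i|<\e'$, and the jumps of $\eta$ outside $\bigcup_i\{|x-\gamma_i|<\e'\}\times Q_i$. These are driven by disjoint sets of clocks, so the product of their exponential martingales is a $\tilde\P$-martingale. As in \eqref{e.budget}, the sum of their costs is at most \eqref{e.entQ'}, where the cost of $\eta$ is computed relative to $\tilde\alpha_b=\tilde c_b\mu$. By \eqref{e.local}, the cost of $\xi^i$ is at least $V(\ell^{d-1}\tau\jj_i-o(1))$. Hence the total of $\psi(j_b|\tilde\alpha_b)$ over the region for $\eta$ is $o(V)$.

Young's inequality now has two consequences. First, $\psi(j_b|\alpha_b)\le2\psi(j_b|\tilde\alpha_b)+C\alpha_b/N$. So by \eqref{e.local},
\begin{equation}\label{e.off}
\cP_+\text{ has a bounded density off }\textstyle\bigcup_i\gamma_i\times\overline{Q_i}.
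\end{equation}
Second, $\sqrt N\|j_b-\tilde\alpha_b\|\to0$ on average in that region. Therefore $J=-\nabla v+F\theta(v)$, where $\theta(v)=(1-v^2)\vartheta(v)$. Thus
\[
\partial_tv=\partial_xH(v)+\Delta v+g^v,\qquad g^v:=-\nabla\cdot(F\theta(v))\in L^2 .
\]

\medskip\noindent\textbf{Step 3: comparison with the reference.}
We claim that in each open tube, for some $G\in L^2$,
\begin{equation}\label{e.kruz}
\partial_t|v-U|-\partial_x\big[\sgn(v-U)(H(v)-H(U))\big]\le\nabla\cdot G .
\end{equation}
Let $\phi$ be smooth with compact support in the tube, and follow $\sum_z\phi\,|\eta_z-\xi_z|$. It changes through $\partial_t\phi$, through moves of discrepancies, and through annihilations. Let $\mathsf d_z$ be the indicator of a discrepancy. Under $\tilde\P$, the net rate of moves across a transverse bond is $\mathsf d_z-\mathsf d_{z+e_i}$. Across a longitudinal bond on which $\pm(\eta-\xi)\ge0$, it is $\mp\frac12(w_z(\eta)-w_z(\xi))$.

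Subtract these compensators from the moves, and apply the entropy inequality to the exponential martingales. The $\Q_N'$-mean of the remainder is $o(V)$ for longitudinal moves. For transverse moves it is at most $V(C\|\nabla\phi\|_2+o(1))$ in absolute value, and it is linear in $\phi$. Along a subsequence it is therefore asymptotic to $V\int G'\cdot\nabla\phi$, for some $G'\in L^2$. For $\phi\ge0$ annihilations decrease the sum, and all other terms are $O(V)$. So the expected number of annihilations in a compact part of the tube is $O(V)$.

Suppose that $\BB_z$ contains discrepancies of both signs. A sequence of at most $K^C$ rings in $\BB_z$ then forces an annihilation. Indeed, pack the particles of $\eta$, and then those of $\xi$, into the rightmost slices. Then push the particles of each slice to the end of a fixed path through that slice. This orders the two configurations. The probability that exactly these clocks ring in unit time, among those touching $\BB_z$, is at least $\pi_N=N^{-o(1)}$.

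Take a periodic array of separated cubes and unit time intervals in a compact part of the tube. Let $\mathcal N$ count those that start with both signs, and let $\mathcal N'$ count those in which the prescribed sequence then occurs. We have $\tilde\P[\exp(\frac12\pi_N\mathcal N-\mathcal N')]\le1$. By the entropy inequality, $\Q_N'[\mathcal N]=O(V/\pi_N)$. This is a vanishing fraction of the $\asymp NV/K^d$ boxes. Averaging over the position of the array, $\eta$ and $\xi$ are ordered on almost all blocks. Lemma~\ref{l.le}(b) and the strong convergence of the block averages now identify the compensators. The transverse one gives $\Delta|v-U|$, which we absorb into $\nabla\cdot G$. This proves \eqref{e.kruz}.

\medskip\noindent\textbf{Step 4: consistency.}
Define $h$ by $\partial_th=H(v)+\Delta h+\widehat{g^v}$ and $h(0)=h_0$, so that $\partial_xh=v$. Inserted into \eqref{e.scheme} with the source $g^v$, it leaves the error
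\[
E_n=\int_{t_n}^{t_{n+1}}e^{(t_{n+1}-t)\Delta}H(v(t))\,dt-(\cS^y_{t_n,t_{n+1}}-\mathrm{Id})\big[e^{\sigma\Delta}h(t_n)\big],\qquad|E_n|\le\sigma .
\]
Apply Proposition~\ref{p.planar} to $(v,J)$ and $G$, on the scale $\sigma$. Take a good sequence $(t_n,x,y)$ in which $y$ is at distance at least $\sigma^{1/4}$ from the faces of the cubes, and let $k$ be a limiting planar wave. Along a subsequence, at most one rescaled defect converges to a line $\gamma$, and the others leave every compact set. Let $\cS$ be the operator with this limiting defect. By Proposition~\ref{p.planar}(b) and Lemma~\ref{l.S},
\[
E_n/\sigma\to k(1,0)-\cS_{0,1}[k(0,\cdot)](0).
\]
We show that this limit is zero. By \eqref{e.off}, $k$ is entropic or is an antishock along $\gamma$. If there is no line $\gamma$, we are done.

Otherwise \eqref{e.kruz} passes to the limit, with right side zero. At almost every point of $\gamma$, the one-sided values $W_\pm$ of $\partial_xk$ satisfy $|W_-+c|=|W_++c|=:a'$. There \eqref{e.kruz} says
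\[
(a'^2-a^2)\big(\sgn(W_+-u_+)-\sgn(W_--u_-)\big)\ge0 .
\]
Since $u_\pm+c=\mp a$, this excludes $a'<a$. If $k$ is an antishock, it also excludes $a'>a$. Along any path $\xi$,
\[
\frac d{dt}k(t,\xi(t))=-\frac{1+\dot\xi^2}2+\frac{(W+\dot\xi)^2}2\quad\text{a.e.,}
\]
where $W$ is a one-sided slope of $k$. The last term is at least $a^2/2$ a.e.\ on $\{\xi=\gamma\}$. Hence $k(1,\cdot)\ge\cS_{0,1}k(0,\cdot)$. For entropic $k$, equality holds because $\cS\ge\HL$. For an antishock, equality is attained by following a characteristic back to $\gamma$ and then following $\gamma$.

The excluded pairs $(t_n,y)$ form a vanishing fraction, so $\sum_n\|E_n\|_*\to0$. By contraction, the scheme with source $g^v$ converges to $h$.

\medskip\noindent\textbf{Step 5: energy estimate and conclusion.}
Let $v_n=\partial_xh_n^\sigma$, and let $v_n'$ be the slope just after $\cS^y$ has acted in \eqref{e.scheme}. Then $v_{n+1}=v_n'+z_n$, where the step function $z_n/\sigma$ converges to $g^v$ in $L^2$. For $k$ with periodic slope, $\int H(\partial_x\HL_tk)\,dx$ decreases in $t$. So Lemma~\ref{l.S} gives
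\[
\int_0^1(\cS k-k)\ge\int_0^1(\HL_\sigma k-k)\ge\sigma\int_0^1H(\partial_x\cS k)-C\sigma^2 .
\]
Sum over the steps and use the convergence of the heights. We get $\limsup\sum_n\sigma\int H(v_n')\le\iint H(v)$. The slopes converge weakly to $v$, and $H$ is a convex quadratic. Hence the interpolations of $v_n'$, of $v_n$, and of $e^{(t-t_n)\Delta}v_n$ all converge to $v$ in $L^2$.

Let $\beta$ be as in (b), now also allowed to depend smoothly on $t$. The heat flow dissipates $\int\beta$ at the rate $\int\beta''|\nabla\cdot|^2$, and $\cS^y$ does not increase $\int\beta$. The source adds at most $\int\beta'(v_n')z_n+C\|z_n\|_2^2$. Summing and using lower semicontinuity,
\begin{equation}\label{e.energy}
\int\beta(t,v(t))+\int_0^t\!\!\int\beta''|\nabla v|^2\le\int\beta(0,v_0)+\int_0^t\!\!\int\big(\partial_t\beta+\beta'g^v\big).
\end{equation}
Put $r(t)=r+t\|g\|_\infty$, and let $\beta$ approximate $(|v|-r(t))_+$. Since $\theta(r(t))=1$, the difference $\ind_{v>r(t)}(g^v-g)$ is the divergence of $-F(\theta(v)-1)\ind_{v>r(t)}$. So it integrates to zero, and similarly on $\{v<-r(t)\}$. The right side of \eqref{e.energy} is then nonpositive, and $|v|\le r'$.

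It follows that $\theta(v)=1$ and $g^v=g$. So $v$ is determined by the deterministic scheme. This proves (a), and shows that $\uu_N\to v$ in $\Q_N$-probability. Part (b) follows from \eqref{e.energy}, because $\int\beta'(v)g=\int\beta''(v)\nabla v\cdot F$. By Proposition~\ref{p.upper} and Lemma~\ref{l.le}(b), the last term of \eqref{e.entQ} is $V(\frac14\int s''(v)|F|^2+o(1))$. The entropy inequality gives (c). \qed

\section{Approximation: proof of the Mesoscopic Theorem}\label{s.lower}

\subsection{Exponential tightness and the upper bound}
For smooth $\phi$, fixed $\theta>0$ and large $N$, applying the generator shows that
\begin{equation}\label{e.tight}
\exp\Big\{\theta V\int\phi\,\uu_N(t)-C_\phi V(\theta+\theta^2)t\Big\}\quad\text{is a supermartingale.}
\end{equation}
As in \cite[Chapter 10]{KL}, this gives exponential tightness, uniformly in the initial condition, and an infinite rate for discontinuous paths.

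Let $u$ be continuous and let $\delta_N\to0$. Suppose that the event $\{\sup_t\dist(\uu_N(t),u(t))<\delta_N\}$ has probability at least $e^{-cV}$ along a subsequence. Condition on it. By \eqref{e.budget} and Proposition~\ref{p.upper}, $\cI_\ell(u)\le c$. This is the local upper bound, uniformly in the initial configuration.

\subsection{The lower bound}
Fix an admissible pair $(u,J)$ and any initial configurations with $\uu_N(0)\to u(0)$. We show that each neighborhood of $u$ has probability at least
\begin{equation}\label{e.goal}
\exp\Big\{-V\Big(\frac14\int s''(u)|J+\nabla u|^2+\|\cP_+\|+o(1)\Big)\Big\}.
\end{equation}

\noindent\textbf{Step 1: moving away from $\pm1$.}
For $\lambda<1$ put $u^\lambda(t)=\lambda u(\lambda t)$. It solves
\[
\partial_tu^\lambda=\partial_xH(u^\lambda)+\Delta u^\lambda-\nabla\cdot F,\qquad F(t)=(\lambda^2J+\lambda\nabla u)(\lambda t).
\]
As $\lambda\to1$ we have $u^\lambda\to u$ and $\limsup\int s''(u^\lambda)|F|^2\le\int s''(u)|J+\nabla u|^2$. The scaling maps planar waves to planar waves, and $\jj(\lambda u_\pm)\le\lambda^3\jj(u_\pm)$. Let $\omega$ be the image of $\cP_+$ under the change of time. By Proposition~\ref{p.planar}, good rescalings of $u^\lambda$ converge, with their traces, to planar waves with slopes in $[-\lambda,\lambda]$. Moreover, the rescalings of $\omega$ asymptotically dominate the positive production of these waves on open sets. Fix $\lambda<\lambda'<r<1$.

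\medskip\noindent\textbf{Step 2: choosing the defects.}
Fix $\e>0$. Let $\tau$ divide $T$, and now put $t_n=n\tau$. Partition $\Y$ into equal cubes $Q$, with centers $y_Q$ and side between $\sqrt\tau/\e$ and $2\sqrt\tau/\e$. Call $(n,Q)$ good if $[t_n,t_{n+1}]\times Q$ meets the good set of $u^\lambda$. As $\tau\to0$, all but a vanishing fraction of the pairs are good.

For a good pair and $x\in\T$, choose a planar wave with slopes in $[-\lambda,\lambda]$ whose derivative is nearest to the rescaling of $u^\lambda$ at $(t_n,x,y_Q)$. The distance tends to zero uniformly. Call $x$ a \emph{candidate} if this wave is an antishock of amplitude at least $\e$ whose line meets $\{0\}\times[-1,1]$. Select a maximal $10\tau$-separated set of candidates. The wave of each selected $x$, scaled back, defines a defect on $[t_n,t_{n+1}]$ with cube $Q$.

The open boxes $(t_n,t_{n+1})\times(x-3\tau,x+3\tau)\times Q$ of the selected points are disjoint. By Step 1 and compactness, each has $\omega$-measure at least $(1-o(1))$ times the cost of its defect. So the total cost of the defects is at most $\|\cP_+\|+o(1)$.

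\medskip\noindent\textbf{Step 3: choosing the field.}
Truncate $F$ at the level $\delta_\tau/\sqrt\tau$, where $\delta_\tau\to0$ slowly. Since $F\in L^2$, the discarded part has $L^1$ norm $o(\sqrt\tau)$. Apply $e^{\tau\Delta}$, mollify in $(t,x)$, and multiply by a function of $(t,x)$ that vanishes in a very thin neighborhood of the segments. The operator $\nabla e^{\tau\Delta}$ has norm $O(\tau^{-1/2})$ on $L^1$ and on $L^\infty$. So we obtain smooth fields $F_\tau\to F$ in $L^2$ such that
\[
-\nabla\cdot e^{\tau\Delta}F=g_1+g_2,\qquad g_1=-\nabla\cdot F_\tau,\qquad\tau\|g_1\|_\infty\to0,\qquad\|g_2\|_1\to0 .
\]
Let $\bar h$ satisfy $\partial_x\bar h=e^{\tau\Delta}u^\lambda$ and $\partial_t\bar h=e^{\tau\Delta}H(u^\lambda)+\Delta\bar h+\hat g_1+\hat g_2$. Let $\cU_n$ be the map $h_0\mapsto h(\tau)$ of Proposition~\ref{p.step} for the $n$-th step, with the field $F_\tau$ and the chosen defects. It is a contraction in $\|\cdot\|_*$. Put $Z_n=\int_{t_n}^{t_{n+1}}e^{(t_{n+1}-t)\Delta}\hat g_2\,dt$.

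\medskip\noindent\textbf{Step 4: consistency.}
We claim that
\begin{equation}\label{e.consistent}
\limsup_{\tau\to0}\sum_n\|\cU_n\bar h(t_n)+Z_n-\bar h(t_{n+1})\|_*\le C\e .
\end{equation}
By Duhamel's formula and $|H|\le\frac12$, the function inside the norm is bounded by $\tau$. So pairs that are not good may be ignored.

Fix a good pair $(n,Q)$, a point $x_0$, and a $1$-Lipschitz function $k_0$ with $k_0(x_0)=0$. Put
\[
e_0(y)=\sup_{|x-x_0|\le\tau}|\bar h(t_n,x,y)-\bar h(t_n,x_0,y)-k_0(x)| .
\]
Compare the scheme for $\cU_n\bar h(t_n)$ with $f(t,y)+\cS^{y_Q}_{t_n,t}k_0(x)$, where $\partial_tf=\Delta f+\hat g_1(t,x_0,\cdot)$ and $f(t_n)=\bar h(t_n,x_0,\cdot)$. Let $e_j(y)$ be their largest absolute difference after $j$ steps on $\{|x-x_0|\le\tau-j\sigma\}$. All slopes stay in $[-1,1]$, so Lemma~\ref{l.S} gives
\[
e_{j+1}\le e^{\sigma\Delta}e_j+\sigma\ind_{y\notin Q}+\sigma\tau\|g_1\|_\infty .
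\]
Iterate and let $\sigma\to0$. At $(x_0,y)$, the function in \eqref{e.consistent} is bounded by
\begin{equation}\label{e.threeterms}
\Big|\cS^{y_Q}_{t_n,t_{n+1}}k_0(x_0)-\int_{t_n}^{t_{n+1}}e^{(\tau+t_{n+1}-t)\Delta}H(u^\lambda)(t,x_0,y)\,dt\Big|+e^{\tau\Delta}e_0(y)+\tau P(y)+o(\tau).
\end{equation}
Here $P(y)$ is the probability that the diffusion generated by $\Delta$ leaves $Q$ within time $\tau$. Its average over $Q$ is $O(\e)$.

Take any sequence of good pairs and points $x_0$. Pass to a subsequence with limiting wave $k$, normalized by $k(0,0)=0$, and choose $k_0(x)=\tau k(0,(x-x_0)/\tau)$. By the convergence of traces, uniformly in $y\in Q$, the second term of \eqref{e.threeterms} is $o(\tau)$ and the integral is $\tau k(1,0)+o(\tau)$. Along a further subsequence there are two cases.

If a selected point stays within $O(\tau)$ of $x_0$, then $k$ is the limit of the antishocks that define its defects. No second selected point stays within $O(\tau)$, since $k$ has only one kink. As seen in Section~\ref{s.step}, an antishock is an exact solution for the operator with its own defect. So the first term of \eqref{e.threeterms} is $o(\tau)$.

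Otherwise $\cS^{y_Q}$ acts as $\HL_\tau$ near $x_0$. The wave $k$ is not an antishock of amplitude larger than $\e$, because the position of its kink would eventually be a candidate, contradicting maximality. So the first term is at most $\tau\e^2/2+o(\tau)$. This proves \eqref{e.consistent}. From now on $\e$ tends to zero slowly with $\tau$.

\medskip\noindent\textbf{Step 5: the approximating path.}
Let $\Pi$ be the map of Lemma~\ref{l.Pi}, which brings slopes back into $[-r,r]$, applied for each $y$. Define
\[
h^\star_0=\bar h(0),\qquad h^\star_{n+1}=\Pi(\cU_nh_n^\star+Z_n).
\]
The differences from $\bar h$ are periodic in $x$, so the lemma applies. Let $v^\star$ be the path that on $[t_n,t_{n+1})$ is the slope given by Proposition~\ref{p.step}, started from $h_n^\star$. The map $\Pi$ does not increase the distance to $\bar h$. So \eqref{e.consistent} gives $\max_n\|h_n^\star-\bar h(t_n)\|_*\to0$. By the equation for $v^\star$, it follows that $v^\star\to u^\lambda$ weakly, uniformly in time.

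Integrate the heights over $[0,1]\times\Y$. Since $\Pi$ only raises them, $\iint H(v^\star)\le\iint H(u^\lambda)+o(1)$. Hence $v^\star\to u^\lambda$ in $L^2$. As $|v^\star|\le r+o(1)$,
\begin{equation}\label{e.costconv}
\int s''(v^\star)|F_\tau|^2\to\int s''(u^\lambda)|F|^2 .
\end{equation}

Next we show that the jumps of $v^\star$ are small. Put $O_n=\int(|v^\star(t_{n+1}-)+\partial_xZ_n|-r)_+$. Choose an even, Lipschitz $\beta$ as in Proposition~\ref{p.step}(b) that vanishes on $[-\lambda',\lambda']$ and has $\beta'(r)=1$. By Lemma~\ref{l.Pi}, the map $\Pi$ lowers $\int\beta$ by at least $O_n$. Summing over the steps,
\[
\sum_nO_n\le\frac14\int\beta''(v^\star)|F_\tau|^2+C\|g_2\|_1\to0,
\]
because $\beta''(v^\star)\to0$ in measure and $|F_\tau|^2$ is uniformly integrable. Using Lemma~\ref{l.Pi} again,
\begin{equation}\label{e.jumps}
\sum_n\|v^\star(t_{n+1})-v^\star(t_{n+1}-)\|_1\le\|g_2\|_1+2\sum_nO_n\to0 .
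\end{equation}

\medskip\noindent\textbf{Step 6: joining the steps.}
If a sequence of configurations converges weakly to $v$, then flipping spins in small boxes produces a sequence that converges to $v'$ and lies at $L^1$ distance at most $\|v-v'\|_1+o(1)$. Run an auxiliary process with the same clocks as $\eta$, and modify it in this way at each $t_n$ to match $v^\star(t_n)$.

Proposition~\ref{p.step}(c) holds for every sequence of initial configurations. So it holds uniformly over any shrinking neighborhoods of $v_0$, and with $\delta$ replaced by a suitable $\delta_N\to0$. By the Markov property, Step 2 and \eqref{e.costconv}, the auxiliary process follows $v^\star$ at a cost of at most $\frac14\int s''(u^\lambda)|F|^2+\|\cP_+\|+o(1)$.

The common clocks create no discrepancies. So on this event the $L^1$ distance between the two processes is at most \eqref{e.jumps} plus $\|v^\star(0)-u(0)\|_1+o(1)$. Let $N\to\infty$, then $\tau\to0$, and then $\lambda\to1$. This proves \eqref{e.goal}.

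The local upper and lower bounds match, which also shows that the rate function is lower semicontinuous. Together with exponential tightness they give the LDP for deterministic initial conditions. Both bounds are uniform over configurations near $u(0)$. Combining them with the static LDP gives the statement in equilibrium. \qed

\section{Hydrodynamic large deviations: proof of the Main Theorem}\label{s.main}

By Proposition~\ref{p.upper}, any conditioning of cost $O(V)$ under which $\uu_N\to u$ forces $\ww_N\to H(u)$. So the Mesoscopic Theorem extends to the pair $(\uu_N,\ww_N)$, with infinite rate unless $w=H(u)$. By the contraction principle, the transverse average of the pair satisfies the LDP with speed $|\Lambda|$ and rate function $\cK_\ell$. Periodic extension shows that $\cK_{n\ell}\le\cK_\ell$ for integers $n\ge1$.

\subsection{Cutting the system into tubes}
Let $M=N$. Cover all but a vanishing fraction of the cross-section by disjoint cubes of side at least $\ell\sqrt N$. Above each cube run the process with periodic boundary conditions, and call the resulting configuration $\eta'$. Use the same initial condition as for $\eta$, and the same clocks on common bonds. The tubes of $\eta'$ are independent.

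\begin{lem}\label{l.cut}
For every $\e>0$, uniformly over such coverings,
\[
\lim_{\ell\to\infty}\limsup_{N\to\infty}N^{-d}\log\P\Big[\sup_{t\le NT}\sum_z\ind_{\eta_z(t)\ne\eta_z'(t)}>\e N^d\Big]=-\infty .
\]
\end{lem}
\begin{proof}
Let $\chi\in[0,1]$ be a function of $z_\perp/\sqrt N$ with bounded first and second derivatives. Take it to vanish outside the cubes and near their faces, and to equal one at distance $1$ or more from the faces. Put $X=\sum_z\chi\,\mathsf d_z$, where $\mathsf d_z$ indicates a discrepancy. Discrepancies are created only where $\chi=0$, and longitudinal jumps do not increase $X$. The net transverse rate is $\mathsf d_z-\mathsf d_{z+e_i}$. Summing by parts, the generator applied to $e^{\theta X}$ is at most $C(\theta+\theta^2)\ell^{-1}N^{d-1}e^{\theta X}$ for large $N$. Hence
\[
\limsup_{N\to\infty}N^{-d}\log\P[\sup X>\e N^d/2]\le-\theta\e/2+CT(\theta+\theta^2)/\ell .
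\]
The sites with $\chi<1$ form a fraction $O(1/\ell)$. Let $\ell\to\infty$ and then $\theta\to\infty$.
\end{proof}

\subsection{The two bounds}
Partition $\T^{d-1}$ into equal cubes $Q$, and let $(u,w)_Q$ be the average of $(u,w)$ over $Y\in Q$. By Jensen's inequality, $\sum_Q|Q|\cK((u,w)_Q)\le\cJ(u,w)$. Along dyadic partitions the sum converges to $\cJ(u,w)$, by martingale convergence, lower semicontinuity and Fatou's lemma. In particular $\cJ$ is lower semicontinuous.

For the upper bound, let $\phi$ equal $\phi_Q\in L^2([0,T]\times\T;\R^2)$ on each $Q$. Use Lemma~\ref{l.cut}, the independence of the tubes, Varadhan's lemma, and the inequality $\cK_\ell^*\le\cK^*$ between Legendre transforms. Letting $\ell\to\infty$,
\[
\limsup_{N\to\infty}N^{-d}\log\P\Big[\exp\Big(N^d\int\phi\cdot(\uu_N,\ww_N)\Big)\Big]\le\sum_Q|Q|\,\cK^*(\phi_Q).
\]
Chebyshev's inequality and $\cK^{**}=\cK$ give the local upper bound with rate $\sum_Q|Q|\cK((u,w)_Q)$, and hence with rate $\cJ$. The state space is compact, so the upper bound holds for all closed sets.

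For the lower bound we may assume that $(u,w)$ does not depend on $Y$ within each $Q$. By the definition of $\cK$, the pair $(u,w)_Q$ is approximated by finite convex combinations $\sum_j\theta_j(v_j,w_j)$ with
\[
\sum_j\theta_j\cK_{\ell_j}(v_j,w_j)\le\cK((u,w)_Q)+\e .
\]
Divide $Q$ into thin slabs that alternate between the types $j$ in the proportions $\theta_j$. The pair that equals $(v_j,w_j)$ on the slabs of type $j$ is weakly close to $(u,w)$. Tile these slabs by cubes of side $\lfloor n\ell_j\sqrt N\rfloor$, and require the transverse average in each tube to be near $(v_j,w_j)$. By independence and $\cK_{n\ell_j}\le\cK_{\ell_j}$, this has probability at least $\exp\{-N^d(\cJ(u,w)+\e+o(1))\}$. For large $n$, Lemma~\ref{l.cut} transfers the bound from $\eta'$ to $\eta$. This proves the LDP.

\subsection{Properties of the rate function}
(a) Almost every slice of a weak solution is a weak solution. So it suffices to show $\cK(v,H(v))=\cK_{\mathrm{JV}}(v,H(v))$ for weak solutions $v$. Paths independent of $y$, with $J=0$, give $\cK\le\cK_{\mathrm{JV}}$.

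Conversely, suppose $\cK(v,H(v))<\infty$, and take convex combinations of admissible pairs whose costs tend to this value. Let $\langle\cdot\rangle$ denote the average over $y$ and over the combination. Then $\langle u\rangle\to v$ and $\langle H(u)\rangle\to H(v)$ weakly. Hence $\langle|u-v|^2\rangle\to0$ in $L^1$. Since $\nabla u\cdot J\le\frac14|J+\nabla u|^2$,
\[
\partial_t\langle s(u)\rangle-\partial_x\langle q(u)\rangle\le\big\langle\cP_++\tfrac14s''(u)|J+\nabla u|^2\big\rangle .
\]
So the limiting dynamical cost is at least $\JV(v)$. The conservation law gives $\langle u(0)\rangle\to v(0)$ weakly, so by convexity the limiting static cost is at least $\int s_0(v(0))$.

(b) Convexity holds by definition. Let $v$ be a small, smooth, nonconstant solution on $[0,T]$. The midpoint of $(v,H(v))$ and $(0,H(0))$ has finite cost, and its density $v/2$ is not a weak solution.

(c) Let $v$ be a weak solution with $\JV(v)<\infty$, and let $\mathsf V(t)$ be the spatial variance of $v(t)$. Let $k$ be the mean-zero primitive of $v-\int v\,dx$. Then $|k|\le1$ and $\partial_tk=H(v)-\int H(v)\,dx$. The entropy production has total variation at most $2\JV(v)+C$. Testing it with $k$ and using \eqref{e.Gamma} gives
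\[
\frac16\int_0^T\mathsf V^2\,dt\le\frac12\int_0^T\!\!\iint\Gamma(v(t,x),v(t,x'))\,dx\,dx'\,dt\le2\JV(v)+C .
\]
Put $\mathsf L(w)=2\big(\int_{T/2}^T-\int_0^{T/2}\big)\int w\,dx\,dt$. Conservation of mass gives $\int_{T/2}^T\mathsf V\,dt\ge\mathsf L(H(v))$. Since $\mathsf V^2\ge2\theta\mathsf V-\theta^2$, for every $\theta>0$ we get
\[
\cK_{\mathrm{JV}}(v,w)\ge\tfrac16\theta\,\mathsf L(w)-\theta^2T-C .
\]
The right side is affine and continuous, so it also bounds the closed convex envelope.

Now take $\ell=\sqrt T$ and $u=\frac12(2t/T-1)_+\cos(2\pi y_1/\ell)$. Here $\cP=0$, and $\nabla u$ and $J$ are $O(T^{-1/2})$. So $\cK$ is bounded, uniformly in $T$, at the transverse average $(v,w)$ of $(u,H(u))$. On the other hand $\mathsf L(w)=T/48$. For small fixed $\theta$, the envelope at $(v,w)$ therefore grows linearly in $T$. \qed

\appendix
\section{Two operations on height functions}

\begin{lem}\label{l.S}
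Write $\cS=\cS^y_{t,t+\sigma}$. Let $k$ be Lipschitz or have a periodic, square-integrable derivative.
\begin{enumerate}
\item[(a)] The operators $\cS$ compose, are monotone, and commute with adding constants. Also $0\le\cS k-\HL_\sigma k\le\frac\sigma2\max_ia_i^2$.
\item[(b)] For almost every $x$, either $\partial_x\cS k=\partial_x\HL_\sigma k$, or $x$ is within $\sigma$ of the endpoint of a defect and $\partial_x\cS k$ is one of its slopes $u_\pm$. In the periodic case, for convex $\beta\ge0$,
\[
\int_0^1\beta(\partial_x\cS k)\le\int_0^1\beta(\partial_xk)+C\sigma\max\beta(u_\pm),
\]
where $C$ depends on the number of defects.
\item[(c)] If $|\partial_xk|$ and all the $|u_\pm|$ are at most $r$, then so are $|\partial_x\cS k|$ and the speed of every maximizing path.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the definition. Maximizing paths exist, because the time spent on a closed set is upper semicontinuous. Modifying the last piece of a path shows that $\cS k$ is continuous, and locally Lipschitz off the endpoints of the defects.

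Let $x$ be off these endpoints, with $\cS k(x)>\HL_\sigma k(x)$. A maximizer spends positive time on the defects. Between two nearby visits to a defect it stays on it, since the segment is straight. So it ends by following a defect for a while and then moving straight to $x$. Varying the exit time gives $(\dot\xi-c)^2=a^2$, that is, $\dot\xi=-u_\pm$. Also, $-\dot\xi$ is a subgradient of $\cS k$ at $x$. This proves the first part of (b). The second part follows because $\HL_\sigma$ does not increase convex integrals of the slope.

Part (b) gives the bound on the slope in (c), at all intermediate times. Off the defects, the velocity of a maximizer is minus a subgradient. On a defect it is $c$. This gives the bound on the speed.
\end{proof}

\begin{lem}\label{l.Pi}
Let $0<\lambda<r$. Let $k$ have a periodic integrable derivative $v$ with mean in $[-\lambda,\lambda]$. There is a function $\Pi k\ge k$, with $\Pi k-k$ periodic, whose derivative $v'$ has the following properties.
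\begin{enumerate}
\item[(a)] Almost everywhere, $v'$ is either $\pm\lambda$ or the truncation of $v$ to $[-r,r]$.
\item[(b)] $\int_0^1|v'-v|\le2\int_0^1(|v|-r)_+$.
\item[(c)] $\sup|\Pi k-\bar k|\le\sup|k-\bar k|$ for every $\lambda$-Lipschitz function $\bar k$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $f=(v-r)_+-(\lambda-v)_+$ and $e(x)=\sup_{x'\ge x}\int_x^{x'}f$. Since $f\le v-\lambda$ has nonpositive mean, $e\ge0$ is periodic and has a zero. Almost everywhere, $e'=-f$ on $\{e>0\}$, while $e'=0$ and $f\le0$ on $\{e=0\}$. So the slope of $k+e$ is the truncation of $v$ to $[\lambda,r]$ on $\{e>0\}$, and is $v\le r$ elsewhere. By periodicity, $\int|e'|=2\int(e')_-\le2\int(v-r)_+$.

On each component of $\{e>0\}$, the function $k+e-\bar k$ is nondecreasing, and it agrees with $k-\bar k$ at the endpoints. So its supremum norm has not increased. Now apply the mirror image of this operation to remove the slopes below $-r$.
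\end{proof}

\end{document}
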